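\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[colorlinks, citecolor = blue]{hyperref}
\usepackage{enumerate}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}
\numberwithin{prop}{section}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bP}{\mathbf P}
\newcommand{\bT}{\mathbf T}
\newcommand{\tg}{\tilde\gamma}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PGSO}{PGSO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Ad}{Ad}
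\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Distinguishing cusp forms on $\GL(3)$]{Ramakrishnan's multiplicity one conjecture for $\GL(3)$ and the closest pairs of cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ramakrishnan conjectured that two cuspidal automorphic representations of $\GL(n)$ are isomorphic if they agree outside a set of primes of density less than $1/2n^2$, and he proved this for $n=2$. We prove it for $n=3$ over every number field. The optimal density is $1/18$ for Hecke eigenvalues and $2/27$ for Euler factors, and we determine all pairs which differ with density less than $1/8$. For representations not induced from characters, where Martin and Walji predicted the density $2/7$, we obtain $1/7$, and we deduce the full prediction from functoriality for $\GL(3)\times\GL(3)$.
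\end{abstract}

\maketitle

\section{Introduction}

This paper concerns two questions about cusp forms on $\GL(3)$:

\begin{enumerate}
\item At what proportion of primes must two different forms differ?

\item How much larger is this proportion if the forms are not induced?
\end{enumerate}

Martin and Walji \cite{MaWa} studied these questions for Artin representations, as a model for the automorphic case, where the necessary analytic tools were missing. Here we treat the automorphic case itself. We answer the first question completely and the second in part.

\subsection{Distinguishing cusp forms}
Let $F$ be a number field, and let $\pi, \pi'$ be unitary cuspidal automorphic representations of $\GL_n(\A_F)$. At an unramified place $v$, write $c_v(\pi)$ for the Satake class and $a_v(\pi) = \tr c_v(\pi)$ for the Hecke eigenvalue. With $\underline{\mathrm{den}}$ denoting lower Dirichlet density, put
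\begin{align*}
\delta(\pi,\pi') &= \underline{\mathrm{den}}\, \{ v : a_v(\pi) \ne a_v(\pi') \}, \\
\delta_L(\pi,\pi') &= \underline{\mathrm{den}}\, \{ v : L(s,\pi_v) \ne L(s,\pi'_v) \},
\end{align*}
so that $\delta_L \ge \delta$.

Ramakrishnan \cite{Ram94a} conjectured that $\delta_L(\pi,\pi') \ge \frac 1{2n^2}$ whenever $\pi \not\simeq \pi'$, and proved this for $n=2$ in \cite{Ram94b}. The conjecture would follow from the Ramanujan conjecture (see \cite{Wal15}), and its analogue for $\ell$-adic representations is a theorem of Rajan \cite{Raj98}. For arbitrary cusp forms with $n \ge 3$, the known results allow only thin exceptional sets, such as those with $\sum q_v^{-2/(n^2+1)} < \infty$ \cite{Raj03}. To our knowledge even the inequality $\delta_L > 0$ has not been established for all pairs on $\GL(3)$; see \cite[Remark 4.1]{RW} for a place where it was wanted.

Our first result contains the conjecture for $n=3$.

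\begin{thm} \label{thm1}
Let $\pi \not\simeq \pi'$ be unitary cuspidal automorphic representations of $\GL_3(\A_F)$. Then
\[ \delta(\pi,\pi') \ge \frac 1{18} \qquad \text{and} \qquad \delta_L(\pi,\pi') \ge \frac 2{27}. \]
Both bounds are attained over every number field $F$.
\end{thm}

Thus a cusp form on $\GL(3)$ is determined by its Euler factors on any set of primes of density greater than $\frac{25}{27}$. The conjectured constant $\frac 1{18}$ is optimal for Hecke eigenvalues but not for Euler factors. The reason is that Serre's extremal examples involve a quadratic twist, which changes the determinant in odd degree.

We in fact find all pairs that come near these bounds. Call $\pi \not\simeq \pi'$ a \emph{Serre pair} if they correspond to irreducible representations $\rho, \rho'$ of the Weil group $W_F$, and there is a Galois extension $K/F$ with group $C_3 \times C_3$ such that $W_K$ acts in $\rho$ and $\rho'$ by scalar characters $\mu$ and $\mu'$. The \emph{order} of the pair is the order $k \in \{2, 3, \dots, \infty\}$ of $\mu/\mu'$.

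\begin{thm} \label{thm2}
Let $\pi \not\simeq \pi'$ be as in Theorem \ref{thm1}.
\begin{enumerate}
\item We have $\delta(\pi,\pi') < \frac 18$ if and only if $\pi, \pi'$ is a Serre pair. If the pair has order $k$, then $\delta(\pi,\pi') = \frac 19 (1 - \frac 1k)$.

\item We have $\delta_L(\pi,\pi') < \frac 18$ if and only if $\pi, \pi'$ is a Serre pair with equal central characters. In that case $\delta_L(\pi,\pi') = \frac 2{27}$.

\item Over every $F$ there is a pair with $\delta(\pi,\pi') = \delta_L(\pi,\pi') = \frac 18$.
\end{enumerate}
\end{thm}

\subsection{Distinguishing primitive forms}
We say $\pi$ is \emph{monomial} if it is induced from a Hecke character of a cubic extension of $F$, Galois or not, and \emph{primitive} otherwise. On $\GL(2)$, Walji \cite{Wal14} showed that excluding induced forms raises Ramakrishnan's bound from $\frac 18$ to $\frac 14$. We prove the following analogue.

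\begin{thm} \label{thm3}
Let $\pi \not\simeq \pi'$ be as in Theorem \ref{thm1}, with $\pi$ primitive. Then
\[ \delta(\pi,\pi') \ge \frac{2-\sqrt 2}4 > \frac 17. \]
If $\pi'$ is also primitive, then $\delta(\pi,\pi') \ge \frac 15$, except possibly when the adjoint lifts $\Ad \pi$ and $\Ad \pi'$ are cuspidal and isomorphic.
\end{thm}

For primitive $3$-dimensional Artin representations the sharp constant is $\frac 27$, attained by $\PSL(2,7)$, and Martin and Walji \cite{MaWa} proposed that $\delta_L \ge \frac 27$ for all primitive cusp forms. We do not prove this unconditionally, but we reduce it to one instance of functoriality.

\begin{thm} \label{thm4}
Let $\pi \not\simeq \pi'$ both be primitive. Suppose there is an isobaric representation of $\GL_9(\A_F)$ with Satake classes $c_v(\pi) \otimes c_v(\pi')^{-1}$ for almost all $v$. Then $\delta_L(\pi,\pi') \ge \frac 27$.
\end{thm}

The difficulty in Ramakrishnan's conjecture is that the Hecke eigenvalues might be very large on a sparse set of primes. As in \cite{Ram94b, Wal14}, we exclude this using their fourth moment, which the adjoint lift controls. Walji \cite{Wal19} used this idea to obtain bounds for $\GL(n)$, and for $\GL(3)$ in particular, under automorphy and cuspidality hypotheses. The sharp statements above require us to treat every way in which the adjoint lift can decompose.

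The key input is the work of Gan \cite{Gan}, who used triality to construct $\Ad \pi$ when $\pi$ has a discrete series component at a finite place. He also sketches the removal of this condition, leaving some details to work in progress with Shin and Takanashi. Since we need arbitrary $\pi$, Section \ref{sec:adjoint} gives an argument for the remaining case within his framework. The statement is his, and serves here only as a tool. Like \cite{Gan}, that section uses the stabilization of the twisted trace formula \cite{MW} and Arthur's classification \cite{Art}. The inputs which those works left open have been supplied in the preprints \cite{AGIKMS} and \cite{HD}.

Section \ref{sec:monomial} treats pairs of monomial forms by character theory. Section \ref{sec:primitive} treats primitive forms and completes the proofs.

\section{Notation and Background}

We write $q_v$ for the norm of a finite place $v$, and $\tilde\tau$ and $\omega_\tau$ for the contragredient and central character of $\tau$. Cuspidal representations of general linear groups are unitary unless stated otherwise. Identities between Satake classes are asserted for almost all $v$, and all lifts are understood in this weak sense.

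\subsection{Isobaric representations}
An isobaric representation is determined by almost all of its Satake classes \cite{JS}. If $\Pi = \boxplus\, m_\tau \tau$ and $\Pi' = \boxplus\, m'_\tau \tau$ are isobaric sums of unitary cuspidal representations, put $\ip{\Pi}{\Pi'} = \sum m_\tau m'_\tau$. By \cite{JS} and \cite{Sha}, the partial Rankin--Selberg $L$-function satisfies
\begin{equation} \label{eq:RS}
-\mathrm{ord}_{s=1} L^V(s, \Pi \times \tilde\Pi') = \ip{\Pi}{\Pi'}.
\end{equation}
We extend the pairing bilinearly to formal differences. A \emph{summand} always means a cuspidal isobaric summand.

We use cyclic base change and automorphic induction \cite{AC}, the lifts $\Ad$ and $\Sym^4$ from $\GL(2)$ \cite{GJ, Kim}, the lift $\Lambda^2$ from $\GL(4)$ \cite{Kim}, and the products on $\GL(2) \times \GL(2)$ and $\GL(2) \times \GL(3)$ \cite{Ram00, KiSh}. Each takes unitary cuspidal representations to isobaric sums of such. Cyclic base change of prime degree $p$ preserves cuspidality on $\GL(n)$ when $p \nmid n$. We also need the following criterion.

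\begin{thm}[Ramakrishnan--Wang {\cite[Theorem A]{RW}}] \label{thm:RW}
Let $\pi$ and $\sigma$ be cuspidal on $\GL(3)$ and $\GL(2)$, and suppose $\pi \boxtimes \sigma$ is not cuspidal. If $\sigma$ is dihedral, then $\pi$ is monomial. If not, then $\pi$ is a twist of $\Ad \sigma$ and all summands of $\pi \boxtimes \sigma$ have even degree.
\end{thm}

Finally, note that $\delta_L(\pi,\pi') \ge \frac 12$ if $\omega_\pi \ne \omega_{\pi'}$.

\subsection{Serre pairs and other examples} \label{sec:serre}
Suppose $\pi, \pi'$ are monomial. Then $c_v(\pi) = \rho(\Fr_v)$ and $c_v(\pi') = \rho'(\Fr_v)$ for irreducible unitary monomial representations $\rho, \rho'$ of $W_F$. Let $G$ be the closure of the image of $\rho \oplus \rho'$, a compact Lie group. The $L$-function of a nontrivial irreducible representation of $G$ is finite and nonzero at $s=1$. Hence Frobenius classes are equidistributed in $G$ for Dirichlet density. The loci where the traces, or the characteristic polynomials, of $\rho$ and $\rho'$ agree are real analytic, so their boundaries have measure zero. Therefore $\delta$ and $\delta_L$ are the Haar measures of the complements of these loci.

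For a Serre pair, let $Z \subset G$ be the closure of the image of $W_K$. It has index at most $9$, and $|\tr \rho|^2 = 9$ on it. Since $|\tr\rho|^2$ has mean $1$, the index is $9$ and $\tr \rho$ vanishes off $Z$. The same holds for $\rho'$, so $\delta = \frac 19 (1 - \frac 1k)$. If $g \notin Z$, then also $g^2 \notin Z$, so $\rho(g)$ has characteristic polynomial $T^3 - \det \rho(g)$. Consequently, if $\omega_\pi = \omega_{\pi'}$, then $k=3$ and $\delta_L = \delta = \frac 2{27}$.

By Shafarevich's theorem, every finite solvable group is a Galois group over $F$. Moreover, an irreducible representation induced from a character of a cyclic cubic extension corresponds to a cusp form. Serre's construction (see \cite[Section 2.2]{MaWa}) takes the product of the Heisenberg group of order $27$ with $C_k$. It compares a $3$-dimensional irreducible representation of the first factor with its twist by a faithful character of the second. This is a Serre pair of order $k$. For $k=2$ it has $\delta = \frac 1{18}$, and for $k=3$ it has $\delta_L = \frac 2{27}$.

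Next let $G = (C_2^2 \times C_2^2) \rtimes C_3$ be the fiber product of two copies of $A_4$ over $C_3$. Let $\rho, \rho'$ be the $3$-dimensional irreducible representations of the two copies. Outside $C_2^2 \times C_2^2$, both have characteristic polynomial $T^3-1$. Inside, their traces, and likewise their characteristic polynomials, differ on just the $6$ elements with exactly one trivial coordinate. So $\delta = \delta_L = \frac 6{48} = \frac 18$, which proves Theorem \ref{thm2}(3).

\section{General Methods}

\subsection{The adjoint lift} \label{sec:adjoint}
Let $\Ad$ denote the representation of $\GL_3(\C)$ on $\mathfrak{sl}_3$.

\begin{prop}[cf.\ \cite{Gan}] \label{prop:adjoint}
For every cuspidal representation $\pi$ of $\GL_3(\A_F)$ there is an isobaric representation $\Ad \pi$ of $\GL_8(\A_F)$ with $c_v(\Ad \pi) = \Ad c_v(\pi)$ for almost all $v$.
\end{prop}

If some $\pi_v$ is supercuspidal, this is contained in \cite[Theorem 1.1]{Gan}. So we assume that no $\pi_v$ is supercuspidal and that $\Ad \pi$ does not exist. The trace formula will then force the discrete spectra of $G_2$ and $\SL_3$ to cancel each other, and we rule this out by positivity.

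Consider functions $u(k) = \sum_j b_j \lambda_j^k$ of $k \ge 1$, where the sum is finite and nonempty, the $\lambda_j \in \C^\times$ are distinct, and $b_j \ne 0$. Call $u$ \emph{leading-positive} if $b_j > 0$ whenever $|\lambda_j|$ is maximal. Such a function is not identically zero. Sums, products and positive multiples of leading-positive functions are leading-positive.

\begin{proof}[Proof of Proposition \ref{prop:adjoint}]
{\bf Step 1: The trace formula.}
Let $\bG$ be the split group $\PGSO_8$, with a pinned triality automorphism $\theta$ and the corresponding split maximal torus $\bT$. By \cite[Section 3]{Gan}, the twisted space $\bG\theta$ has three elliptic endoscopic data, with split groups
\[ \bH_1 = G_2, \qquad \bH_2 = \SL_3, \qquad \bH_3 = \SO_4. \]
The standard representation of $\hat\bG = \Spin_8(\C)$ restricts to their dual groups as $7+1$, $\Ad$ and $4+3+1$ respectively.

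Let $\sigma_0$ be a cuspidal representation of $\SL_3(\A_F)$ in the restriction of $\pi$. Take a sufficiently large finite set $V$ of places, containing the archimedean ones, outside which $\sigma_0$ is unramified. Let $\nu$ and $c$ be the images, for $\bG$, of the infinitesimal character of $\sigma_0$ and of its Satake classes outside $V$. The stabilization \cite[X.8.1]{MW} gives
\begin{equation} \label{eq:stf}
I^{\bG\theta}_{\mathrm{disc},\nu,c}(f) = \sum_{i=1}^3 \iota_i\, S^{\bH_i}_{\mathrm{disc},\nu,c}(f^{\bH_i}), \qquad \iota_i > 0.
\end{equation}
Here $f$ is a test function on $\bG(F_V)\theta$ which is $K$-finite at infinity (and zero on the nonsplit real $K$-forms), and $f^{\bH_i}$ is its transfer. The subscripts retain the representations unramified outside $V$ whose parameters map to $(\nu, c)$. The distributions on the right are stable.

The left side is a combination of twisted characters of automorphic representations of $\bG$ with Satake classes $c$. Such a representation could be pulled back to $\SO_8$ and lifted to $\GL_8$ by \cite{Art}, producing $\Ad \pi$. So the left side vanishes.

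By its recursive definition, $S^{\bH_i}_{\mathrm{disc}}$ differs from the trace on the discrete spectrum of $\bH_i$ by terms from automorphic representations of smaller groups. These groups arise by repeatedly passing to proper Levi subgroups and proper endoscopic groups. They are $\GL_2$, $\PGL_3$, $\SO_4$, and tori split by a cyclic extension of degree at most $3$. For each of them the relevant lift to $\GL_8$ is known:
\begin{itemize}
\item for $\GL_2$ it is a sum of twists of $\Sym^j$ with $j \le 2$;
\item for $\PGL_3$ it is $3 + \tilde 3 + 1 + 1$;
\item for $\SO_4$ it is $4+3+1$, which exists by \cite{Ram00, GJ};
\item for the tori it is given by automorphic induction.
\end{itemize}
So none of these groups contributes to the $c$-part, and neither does $\bH_3$. Thus \eqref{eq:stf} becomes
\begin{equation} \label{eq:cancel}
\sum_{i=1}^2 \iota_i \sum_{\sigma \in \mathcal A_i} m(\sigma) \tr \sigma_V(f^{\bH_i}) = 0.
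\end{equation}
Here $\mathcal A_i$ is the $(\nu,c)$-part of the discrete spectrum of $\bH_i$, and $m(\sigma) > 0$ is the multiplicity. Each inner sum is a stable distribution, and $\sigma_0 \in \mathcal A_2$.

\medskip
{\bf Step 2: Transfer factors on a Levi subspace.}
We normalize orbital integrals by the square root $|D|^{1/2}$ of the Weyl discriminant, and accordingly omit $\Delta_{IV}$ from the transfer factors $\Delta_{i,v}$. The Levi subgroup of $\bG$ attached to the three outer nodes of the Dynkin diagram is
\[ \bM = \GL_2^3 / \{ (t_1,t_2,t_3) \in \mathbb G_m^3 : t_1t_2t_3 = 1 \}, \]
and $\theta$ permutes its factors. Put $\bL = \GL_2$. With a suitable numbering, the map $\Nm : (g_1,g_2,g_3)\theta \mapsto g_1g_2g_3$ induces a bijection from $\bM(F_v)$-classes in $\bM(F_v)\theta$ to conjugacy classes in $\bL(F_v)$. The group $\bL$ is the principal endoscopic group of $\bM\theta$, and transfer to it is a positive multiple of integration along the fibers of $\Nm$. It is a Levi subgroup of both $\bH_1$ and $\bH_2$ \cite[Section 3.3]{Gan}.

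The data $\bH_1, \bH_2$ can be defined by elements $s_i \hat\theta$ with $s_i$ central in $\hat\bM$. Indeed $s_1 = 1$, while $s_2$ is killed by the three outer simple roots and sent by the middle one to a primitive cube root of unity. So both data induce the principal datum on $\bM\theta$, for which the relative factors $\Delta_I, \Delta_{II}, \Delta_{III}$ of \cite[Chapter 4]{KoSh} are trivial. Transfer factors are compatible with Levi subspaces \cite[I.3]{MW}. Hence
\[ \Delta_{i,v}(\Nm \tg, \tg) = \epsilon_{i,v} \]
is independent of the strongly regular element $\tg \in \bM(F_v)\theta$.

For $v \notin V$, apply the fundamental lemma at a strongly regular $\tg \in \bT(\mathcal O_v)\theta$. The centralizers of $\tg$ and $\Nm\tg$ are split tori, so each side consists of one positive orbital integral. This gives $\epsilon_{i,v} > 0$. The adelic transfer factor is $1$ on rational pairs \cite[Section 7.3]{KoSh}, so $\prod_v \epsilon_{i,v} = 1$. Therefore
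\begin{equation} \label{eq:sign}
\prod_{v \in V} \epsilon_{i,v} > 0 \qquad (i=1,2).
\end{equation}

The $\theta$-fixed Weyl group is $W(G_2) = W(\SL_3) \times \{\pm 1\}$. So the stable classes corresponding to $\tg$ are that of $\Nm \tg$ in $\bH_1$, and those of $(\Nm \tg)^{\pm 1}$ in $\bH_2$. The Weyl element $-1$ has a $\theta$-fixed representative in $\bG(F)$, which normalizes $\bM$ and inverts the class of $\Nm \tg$. It follows that $\Delta_{2,v}((\Nm \tg)^{-1}, \tg) = \epsilon_{2,v}$ as well.

\medskip
{\bf Step 3: Finite places.}
Let $v \in V$ be finite. Let $z \in \bL(F_v)$ be the scalar matrix given by a uniformizer, and let $J \subset \GL_2(\mathcal O_v)$ be a principal congruence subgroup. For $k \ge 1$, let $\phi_{\pm k}$ be the characteristic function of $z^{\pm k} J$ divided by $\mathrm{vol}(J)$. Put $\Omega_k = \Nm^{-1}(z^kJ)$, and choose $\tilde\phi_k \in C_c^\infty(\Omega_k)$ with transfer $\phi_k$.

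Every element of $\Omega_k$ strictly contracts the unipotent radical of one fixed parabolic subgroup with Levi factor $\bM$, strictly expands the opposite radical, and has eigenvalues of absolute value $1$ on $\mathrm{Lie}\,\bM$. So the conjugation map $\bG(F_v) \times \Omega_k \to \bG(F_v)\theta$ is a submersion, and an element of $\bG(\bar F_v)$ carrying one point of $\Omega_k$ to another lies in $\bM(\bar F_v)$. In particular, stably conjugate points of $\Omega_k$ are conjugate. By Harish-Chandra descent there is a function $f_{v,k}$ on $\bG(F_v)\theta$ whose orbital integrals equal those of $\tilde\phi_k$ on $\Omega_k$, and vanish on classes which miss $\Omega_k$. In the same way, $\phi_{\pm k}$ gives a function $f^{i,\pm}_{v,k}$ on $\bH_i(F_v)$.

By Step 2, up to positive constants depending only on measures, the transfers of $f_{v,k}$ to $\bH_1$ and $\bH_2$ are
\[ \epsilon_{1,v}\, f^{1,+}_{v,k} \qquad \text{and} \qquad \epsilon_{2,v} \bigl( f^{2,+}_{v,k} + f^{2,-}_{v,k} \bigr). \]
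Let $\bP_i^\pm \subset \bH_i$ be the parabolic subgroup with Levi factor $\bL$ whose radical is contracted by $z^{\pm 1}$, and let $r_i^\pm$ be its normalized Jacquet functor. Casselman's theorem \cite{Cas} says that the normalized characters of $\sigma_v$ and $r_i^\pm(\sigma_v)$ agree at regular points of $z^{\pm k}J$. The Weyl integration formula then gives
\begin{equation} \label{eq:jacquet}
\tr \sigma_v(f^{i,\pm}_{v,k}) = \tr \bigl( z^{\pm k} \mid r_i^\pm(\sigma_v)^J \bigr).
\end{equation}
As a function of $k$, this is zero if $r_i^\pm(\sigma_v)^J = 0$, and leading-positive otherwise.

The groups $\bP_2^\pm$ represent both classes of maximal parabolic subgroups of $\SL_3$, and $\sigma_{0,v}$ is not supercuspidal. So we may choose $J$ small enough that one of the spaces $r_2^\pm(\sigma_{0,v})^J$ is nonzero.

By Jacquet's lemma, $r_i^\pm(\sigma_v)^J \ne 0$ bounds the level of $\sigma_v$. The infinitesimal characters lie in a finite set. Hence, once the finite components of $f$ are the $f_{v,k}$, only a finite set of $\sigma$, independent of $k$, contributes to \eqref{eq:cancel}.

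\medskip
{\bf Step 4: Archimedean places.}
For each $k$, \eqref{eq:cancel} now says that the transfers to $\bG(F_\infty)\theta$ of two stable virtual characters $\Theta_1, \Theta_2$ have sum zero. By the Weyl integration formula, the transfer of $\Theta_i$ is a locally integrable function which is continuous on the strongly regular set. Its normalized value at $\tg$ is a positive constant times
\[ \sum_\gamma \Delta_{i,\infty}(\gamma, \tg)\, |D(\gamma)|^{1/2} \Theta_i(\gamma), \]
where $\gamma$ runs over the corresponding stable classes. As $K$-finite functions are dense, the sum of the two transfers vanishes at every strongly regular point.

For $v \mid \infty$, choose a diagonal matrix $h_v \in \bL(F_v)$ with positive real entries on which no root of $G_2$ is trivial. We evaluate at the point with components $(h_v^k,1,1)\theta$. Put
\[ u^\pm_{\sigma_v}(k) = |D(h_v^{\pm k})|^{1/2}\, \Theta_{\sigma_v}(h_v^{\pm k}). \]
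By Step 2, the factor contributed by $\sigma_v$ is $\epsilon_{1,v} u^+_{\sigma_v}(k)$ for $\bH_1$, and $\epsilon_{2,v}(u^+_{\sigma_v}(k) + u^-_{\sigma_v}(k))$ for $\bH_2$.

Let $\mathfrak n$ be the nilradical of the Borel subgroup $B$ contracted by $h_v^{\pm 1}$, and let $\delta_B$ be the modulus character. Hecht and Schmid \cite[Theorem 3.6]{HS} proved that
\[ u^\pm_{\sigma_v}(k) = \sum_p (-1)^p \tr \bigl( h_v^{\pm k} \mid H_p(\mathfrak n, \sigma_v) \otimes \delta_B^{-1/2} \bigr). \]
These spaces are finite dimensional, and $H_0 \ne 0$ by Casselman's subrepresentation theorem. Every exponent of $H_p$ with $p > 0$ is an exponent of $H_0$ plus a nonempty sum of roots of $\mathfrak n$ \cite[Proposition 2.32]{HS}. So the eigenvalues of largest absolute value occur only in $H_0$, and $u^\pm_{\sigma_v}$ is leading-positive.

In view of \eqref{eq:sign} and \eqref{eq:jacquet}, we have written zero as a finite sum of functions of $k$, each of which is zero or leading-positive. The term of $\sigma_0$ is leading-positive. This is a contradiction.
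\end{proof}

\subsection{Mean values} \label{sec:means}
Let $S$ be a set of places of lower density $\delta$. Choose $s_j \to 1^+$ along which this lower density is attained, and a nonprincipal ultrafilter. Taking the limit along the ultrafilter, define
\[ \E(\varphi) = \lim_j \frac{\sum_v \varphi(v) q_v^{-s_j}}{\log (1/(s_j-1))} \]
whenever $\sum |\varphi(v)| q_v^{-s} = O(\log \frac 1{s-1})$. Then $\E$ is a positive linear functional with $\E(1) = 1$ and $\E(1_S) = \delta$. Write $a_\tau$ for the function $v \mapsto a_v(\tau)$.

By Proposition \ref{prop:adjoint}, the product $\pi \boxtimes \tilde\pi = 1 \boxplus \Ad \pi$ always exists.

\begin{lemma} \label{lem:means}
Let $\pi, \pi'$ be cuspidal on $\GL(3)$. If $\pi \boxtimes \tilde\pi'$ exists as an isobaric representation, then its summands are unitary. Furthermore,
\[ \E(a_\tau \overline{a_{\tau'}}) = \ip{\tau}{\tau'} \]
whenever each of $\tau, \tau'$ is cuspidal on $\GL(3)$ or is a unitary twist of a summand of such a product.
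\end{lemma}

\begin{proof}
For any unitary cuspidal $\tau$, the series $\log L^V(s, \tau \times \tilde\tau)$ has nonnegative coefficients. So \eqref{eq:RS} gives
\begin{equation} \label{eq:upper}
\sum_v |a_v(\tau)|^2 q_v^{-s} \le \log \frac 1{s-1} + O(1).
\end{equation}
By unitarity, the eigenvalues of $c_v(\pi)$ have absolute values $r_v, 1, r_v^{-1}$, where $1 \le r_v \le |a_v(\pi)| + 2$. Define $r'_v$ similarly. By \eqref{eq:upper}, $r_vr'_v$ does not tend to infinity. The central character of $\pi \boxtimes \tilde\pi'$ is unitary, so a nonunitary summand would force $r_vr'_v \ge q_v^t$ for some $t>0$ and almost all $v$. This proves the first assertion.

Applying \eqref{eq:upper} to the summands of $\pi \boxtimes \tilde\pi$, we get $\sum r_v^4 q_v^{-s} = O(\log\frac 1{s-1})$. So for any $\tau$ in the statement, the spectral radius $R_v$ of $c_v(\tau)$ satisfies $\sum R_v^2 q_v^{-s} < \infty$ for $s>1$. By \cite{LRS}, $R_v \le q_v^{1/2 - \kappa}$ for some $\kappa > 0$. Thus
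\[ \sum_v \sum_{j \ge 2} R_v^{2j} q_v^{-j} \ll \sum_v R_v^2 q_v^{-1-2\kappa} < \infty. \]
Hence higher prime powers contribute $O(1)$ to $\log L^V(s, \tau \times \tilde\tau')$, and the second assertion follows from \eqref{eq:RS}.
\end{proof}

The next lemma applies in two settings. In the first, $a = a_\pi$ and $b = a_{\pi'}$ for cuspidal $\pi \not\simeq \pi'$ on $\GL(3)$. In the second, $a$ and $b$ are distinct irreducible characters of a compact group, and $\E$ is the Haar integral. In both we put $S = \{a \ne b\}$, $\delta = \E(1_S)$, and
\begin{gather*}
X = |a|^2, \qquad Y = |b|^2, \\
M = \E(X^2), \quad M' = \E(Y^2), \quad P = \E(XY), \quad Q = \mathrm{Re}\, \E(a^2 \bar b^2).
\end{gather*}
Then $\E(X) = \E(Y) = 1$, $\E(a \bar b) = 0$ and $Q \le P$. We write $\|\varphi\|^2 = \E(|\varphi|^2)$.

\begin{lemma} \label{lem:ineq}
\begin{enumerate}
\item If $W = X$ or $W = \frac 12(X+Y)$, then
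\[ \delta \ge \frac 1{1 + (\sqrt P + \|W-1\|)^2}. \]

\item If $\mathrm{Re}\, \E((X+Y) a \bar b) \ge 0$, then
\[ \delta \ge \frac 4{M + M' + 4P + 2Q}. \]
This hypothesis holds for compact groups, and for cusp forms such that $\pi \boxtimes \tilde\pi'$ exists.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $m = \E(a \bar b\, 1_{S^c}) = \E(W 1_{S^c})$. We also have $m = -\E(a \bar b\, 1_S)$. The Cauchy--Schwarz inequality gives
\[ m^2 \le (1-\delta)\, \E(XY 1_{S^c}) \qquad \text{and} \qquad m^2 \le \delta\, \E(XY 1_S). \]
Adding these with weights $\delta$ and $1-\delta$, we get $m^2 \le P \delta(1-\delta)$. On the other hand,
\[ 1 - \delta - m = \E\bigl( (W-1)(1_S - \delta) \bigr) \le \|W-1\| \sqrt{\delta(1-\delta)}. \]
So $1 - \delta \le (\sqrt P + \|W-1\|)\sqrt{\delta(1-\delta)}$, which is (1).

For (2), we have $4 = (\E|a-b|^2)^2 \le \delta\, \E|a-b|^4$ and
\[ \E|a-b|^4 = M + M' + 4P + 2Q - 4\, \mathrm{Re}\, \E((X+Y) a \bar b). \]
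In the two situations named, the last mean is a sum of multiplicities.
\end{proof}

\section{Monomial representations} \label{sec:monomial}

In this section we prove the following.

\begin{prop} \label{prop:monomial}
Let $\rho, \rho'$ be inequivalent irreducible monomial representations of degree $3$ of a compact group $G$, with characters $a, b$. Then $\delta \ge \frac 18$, unless $\rho$ and $\rho'$ are both scalar on an open normal subgroup $Z$ with $G/Z \simeq C_3 \times C_3$.
\end{prop}

\subsection{Reduction to a common inducing subgroup}
The group $G$ permutes three lines in $\rho$ through a transitive subgroup of $S_3$. Let $A$ be the kernel of this action and $G_0$ the preimage of $A_3$. Then $X=1$ off $G_0$, and $a=0$ on $G_0 \setminus A$. Define $A'$ and $G_0'$ similarly for $\rho'$.

Suppose $G_0 \ne G_0'$, say $G_0 \not\subset G_0'$. The set $G_0 \setminus G_0'$ has measure at least $\frac 14$, and $Y=1$ on it. As $A$ and $G_0 \cap G_0'$ have coprime indices in $G_0$, we have $a=0$ on two thirds of this set. So $\delta \ge \frac 16$.

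Suppose $G_0 = G_0' \ne G$, and let $\varepsilon$ be the quadratic character with kernel $G_0$. By determinants, neither representation is isomorphic to its own twist by $\varepsilon$. Orthogonality then gives $\E(\frac{1-\varepsilon}2 |a-b|^2) \ge 1$. Since $|a-b|^2 \le 4$ off $G_0$, we get $\delta \ge \frac 14$.

Now let $G_0 = G_0' = G$, and suppose $\rho, \rho'$ are not induced from a common normal subgroup of index $3$. Then $\rho|_{A'}$ is irreducible, so $X$ has integral $\frac 23$ over $G \setminus A'$, where $b=0$. As $X \le 9$, the set where $a \ne 0$ and $b=0$ has measure at least $\frac 2{27}$. By symmetry, $\delta \ge \frac 4{27} > \frac 18$.

\subsection{Comparing characters}
It remains to treat $A = A'$ of index $3$. We may assume $\rho \oplus \rho'$ is faithful, so that $A$ is abelian. Let $t$ generate $G/A$. On $A$ we have $a = \lambda_1 + \lambda_2 + \lambda_3$ for distinct characters with $\lambda_{j+1} = \lambda_j^t$. Put
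\[ x = \lambda_1/\lambda_2, \qquad y = x^t, \qquad z = y^t, \qquad Z = \ker x \cap \ker y. \]
Then $xyz=1$, and $X = 3 + \sum_{r \in R} r$ on $A$, where $R$ is the multiset $\{x^{\pm 1}, y^{\pm 1}, z^{\pm 1}\}$. There are three types.

\begin{enumerate}[(i)]
\item $x=y$. Then $[A:Z] = 3$, $X = 9 \cdot 1_Z$ and $M=9$. As $\rho$ is irreducible, $G/Z$ is not cyclic, so $G/Z \simeq C_3 \times C_3$.

\item $x^2=1$. Then $X$ takes only the values $1$ and $9$ on $A$, and $M=7$.

\item The six elements of $R$ are distinct. Then $M=5$.
\end{enumerate}

Define $\lambda'_j, x', R', Z'$ similarly. Each of $R, R'$ is a single orbit under $t$ and inversion, so they are disjoint or equal.

\medskip
{\bf Case I:} $R \cap R' = \emptyset$. Here $P=3$, so Lemma \ref{lem:ineq}(2) gives $\delta \ge 4/(M+M'+18)$. This is at least $\frac 18$ unless one representation, say $\rho$, has type (i) and the other has type (i) or (ii). If $\rho'$ has type (ii), then $a = 0 \ne b$ on $A \setminus Z$, so $\delta \ge \frac 29$. If $\rho'$ has type (i), then $Z \ne Z'$, and $X \ne Y$ on the symmetric difference of $Z$ and $Z'$. So $\delta \ge \frac 4{27}$.

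\medskip
{\bf Case II:} $R = R'$. Then $Z = Z'$ and the types agree. Type (i) is the exception in the proposition, so we exclude it. After renumbering the $\lambda_j$ cyclically, $x' = x^{\pm 1}$. Then $\psi = \lambda'_1 \lambda_1^{\mp 1}$ is $t$-invariant, and on $A$ we have $b = \psi a$ or $b = \psi \bar a$. In type (ii) we may take the first alternative.

First suppose $b = \psi a$, so $\psi \ne 1$. The character $a$ vanishes on $A$ only where $x$ and $y$ equal the same primitive cube root of unity. This happens on at most two cosets of $Z$. If it happens at all, we are in type (iii), and $[A:Z]$ is infinite or a multiple of $3$ exceeding $6$. So the zeros of $a$ fill at most $\frac 29$ of $A$.

If $\psi^2 \ne 1$, it follows that $a \ne b$ on at least $\frac 23 - \frac 29 = \frac 49$ of $A$. If $\psi^2=1$, then $\psi^{1+t+t^2} = \psi \ne 1$. But $1+t+t^2$ kills the group generated by $x$ and $y$, which is the dual of $A/Z$. So $\psi$ is nontrivial on $Z$, and $a \ne b$ on at least $\frac 12 \cdot \frac 79$ of $A$. Either way $\delta \ge \frac 7{54} > \frac 18$.

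Now suppose $b = \psi \bar a$ and the type is (iii). Then $M = M' = P = 5$, and $3Q$ is the multiplicity of $\psi^2$ in $(\lambda_1+\lambda_2+\lambda_3)^4$. If $Q \le 1$, Lemma \ref{lem:ineq}(2) gives $\delta \ge \frac 18$. Otherwise some quartic monomial other than the $\lambda_j^4$ equals $\psi^2$, and so is $t$-invariant. It cannot be $\lambda_j \cdot \lambda_1\lambda_2\lambda_3$ or $(\lambda_1\lambda_2\lambda_3/\lambda_j)^2$, because $x^2 \ne 1$. Hence $\lambda_1^3\lambda_2$ or $\lambda_1\lambda_2^3$ is invariant, that is, $x^3y = 1$ or $xy^3 = 1$.

Applying $t$ and using $xyz=1$, we find that $R$ consists of the nontrivial elements of a group of order $7$. So $Z$ has measure $\frac 1{21}$, and $X = Y = 2$ on $A \setminus Z$. The average of $|a-b|^2$ over $Z$ is $0$ or $18$, and $|a-b|^2 \le 8$ elsewhere. Therefore $2 \le \frac{18}{21} + 8\delta$, so $\delta \ge \frac 17$.

This completes the proof of Proposition \ref{prop:monomial}.

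\section{Primitive representations} \label{sec:primitive}

\subsection{Decomposition of the adjoint lift}
The following trichotomy is part of Gan's cuspidality criterion \cite[Theorem 1.2]{Gan}, which is stated for lifts passing through $\PGSO_8$. We give a proof using only Proposition \ref{prop:adjoint}, and record what we need about Hecke eigenvalues.

\begin{prop} \label{prop:types}
Let $\pi$ be primitive. Then one of the following holds.
\begin{enumerate}[(A)]
\item $\Ad \pi$ is cuspidal.

\item $\pi$ is a twist of $\eta = \Ad \sigma$ for a non-dihedral cusp form $\sigma$ on $\GL(2)$, and $\Ad \pi = \eta \boxplus \xi$, where $\xi = \Sym^4 \sigma \otimes \omega_\sigma^{-2}$ is cuspidal.

\item $\Ad \pi = \tau_1 \boxplus \tau_2$, where $\tau_1 \not\simeq \tau_2$ are cuspidal on $\GL(4)$. Their central characters both equal the character $\varepsilon$ of a quadratic extension $K/F$. Moreover $|a_v(\pi)| = 1$ on a set of lower density at least $\frac 34$, which contains almost all places inert in $K$.
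\end{enumerate}
\end{prop}

\begin{proof}
If $\Ad \pi$ had a summand $\chi$ of degree $1$, then \eqref{eq:RS} would give $\chi \ne 1$ and $\pi \otimes \chi \simeq \pi$. So $\pi$ would be monomial by \cite{AC}. If it had a summand $\sigma$ of degree $2$, then $\ip{\pi \boxtimes \sigma}{\pi} = \ip{\sigma}{\pi \boxtimes \tilde\pi} > 0$. So $\pi \boxtimes \sigma$ would have a summand of degree $3$, contrary to Theorem \ref{thm:RW}. Hence the degrees of the summands are $8$, $3+5$ or $4+4$.

Suppose $\Ad \pi = \eta \boxplus \xi$ with degrees $3$ and $5$. Then $\eta$ is self-dual, so $\eta = \Ad \sigma \otimes \varepsilon$ with $\sigma$ non-dihedral and $\varepsilon^2 = 1$ \cite{Ram14}. Let $K$ be the field cut out by $\varepsilon$, possibly $F$ itself. The base changes $\pi_K$, $\eta_K = \Ad \sigma_K$ and $\xi_K$ are cuspidal, and
\[ \ip{\pi_K \boxtimes \sigma_K}{\pi_K \boxtimes \sigma_K} = \ip{1 \boxplus \Ad \pi_K}{1 \boxplus \Ad \sigma_K} = 2. \]
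By Theorem \ref{thm:RW}, $\pi_K = \Ad \sigma_K \otimes \chi$. As $\Ad \pi_K$ has no summand of degree $1$, $\pi_K$ has no nontrivial self-twist. So $\chi$ is Galois invariant and descends to $F$. Thus $\pi$ is a twist of $\Ad \sigma$. Then $\Ad\pi = \Ad\sigma \boxplus (\Sym^4\sigma \otimes \omega_\sigma^{-2})$, and we are in case (B).

Suppose $\Ad \pi = \tau_1 \boxplus \tau_2$ with degrees $4$ and $4$. We use the fact that if a semisimple matrix has eigenvalue $1$, then the sum of its even exterior powers has the same eigenvalues as the sum of its odd ones. At almost every $v$, one of the $c_v(\tau_i)$ has eigenvalue $1$. If $\tau_2 \simeq \tilde\tau_1$, then both do, so
\[ 1 \boxplus \Lambda^2 \tau_1 \boxplus \omega_{\tau_1} \simeq \tau_1 \boxplus (\tilde\tau_1 \otimes \omega_{\tau_1}), \]
which is absurd. Since $\Ad \pi$ is self-dual with trivial central character, the $\tau_i$ are therefore distinct and self-dual, with a common central character $\varepsilon$ satisfying $\varepsilon^2=1$.

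Assume $\varepsilon = 1$, and consider the formal differences $D_i = (1 \boxplus 1 \boxplus \Lambda^2\tau_i) - 2\tau_i$. At almost every place, one of them has zero virtual Satake class. So $L^V(s, D_1 \times \tilde D_2) = 1$, and
\[ 0 = \ip{D_1}{D_2} = \ip{1 \boxplus 1 \boxplus \Lambda^2\tau_1}{1 \boxplus 1 \boxplus \Lambda^2\tau_2} - 2\ip{\Lambda^2\tau_1}{\tau_2} - 2\ip{\tau_1}{\Lambda^2\tau_2}. \]
The first term is at least $4$, and the amount subtracted is at most $4$. If some $\Lambda^2\tau_i$ contains $1$, the first term is at least $6$. Otherwise both $\tau_i$ are of orthogonal type, and so descend to the split group $\SO_4$ \cite{GRS}. Each $\Lambda^2\tau_i$ is then a sum of two adjoint lifts from $\GL(2)$, and nothing is subtracted. Both cases are contradictory, so $\varepsilon \ne 1$.

Let $K$ be the field cut out by $\varepsilon$. Then $\pi_K$ is cuspidal, and each $\tau_{i,K}$ has trivial central character and is cuspidal or of type $2+2$. By what we have just proved, applied over $K$, $\pi_K$ is monomial. Its inducing cubic extension is not Galois, since $\Ad \pi_K$ has no summand of degree $1$. So at half of the places of $K$, Frobenius acts on the three lines as a transposition, and the Hecke eigenvalue has absolute value $1$. This gives $|a_v(\pi)| = 1$ on a set of split places of $F$ of lower density at least $\frac 14$.

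At an inert place, $c_v(\tau_1)$ is self-dual of determinant $-1$, and so has eigenvalue $-1$. Hence two eigenvalues of $c_v(\pi)$ have sum zero. By unitarity all three have absolute value $1$, so $|a_v(\pi)| = 1$. We are in case (C).
\end{proof}

\subsection{Comparing Hecke eigenvalues} \label{sec:compare}
We now prove Theorem \ref{thm3}, using the notation of Section \ref{sec:means}. By Lemma \ref{lem:means} and Proposition \ref{prop:types},
\[ P = 1 + \ip{\Ad \pi}{\Ad \pi'}, \qquad \|X-1\|^2 = M-1 = \ip{\Ad \pi}{\Ad \pi} \le 2. \]

First suppose $P=1$. Lemma \ref{lem:ineq}(1) with $W=X$ gives
\[ \delta \ge \frac 1{1 + (1+\sqrt 2)^2} = \frac{2 - \sqrt 2}4. \]
If $\pi'$ is also primitive, take $W = \frac 12(X+Y)$. As $X-1$ and $Y-1$ are orthogonal, $\|W-1\| \le 1$, and we get $\delta \ge \frac 15$.

Now suppose $P>1$, so the adjoint lifts share a summand. We go through the types of $\pi$.

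\medskip
{\bf Type (A).} Here $\Ad \pi \simeq \Ad \pi'$, $P=2$ and $\|X-1\| = 1$. Lemma \ref{lem:ineq}(1) again gives $\delta \ge \frac{2-\sqrt 2}4$.

\medskip
{\bf Type (B).} If $\eta$ occurs in $\Ad \pi'$, then $\ip{\pi' \boxtimes \sigma}{\pi' \boxtimes \sigma} \ge 2$. By Theorem \ref{thm:RW}, $\pi' = \pi \otimes \psi$ for a unitary character $\psi \ne 1$. Put
\[ w = |1-a_\psi|^2, \qquad \varphi = w \bigl( 1 - \tfrac 14 (1 - a_\xi)^2 \bigr). \]
The function $a_\xi = a_\eta^2 - a_\eta - 1$ is real, so $\varphi \le w$. Off $S$ we have $a_\psi = 1$ or $a_\eta = 0$, so $\varphi = 0$ there. Also $\E(w) = 2$ and $\E(w(1-a_\xi)^2) = 4 - 2\ip{\xi \otimes \psi}{\xi} \le 4$. Hence $1 \le \E(\varphi) \le \delta \sup w$. This gives $\delta \ge \frac 14$, and $\delta \ge \frac 13$ if $\psi^3=1$.

Otherwise $\xi$ occurs in $\Ad \pi'$ and $\eta$ does not. Over the Galois closure of any cubic extension, $\xi$ remains cuspidal. The adjoint lift of a form induced from that extension becomes a sum of characters there. So $\pi'$ is primitive, of type (B), with $\xi' \simeq \xi$ and $\eta' \not\simeq \eta$.

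Write $c_v(\eta) = \{\beta^{\pm 1}, 1\}$, so that $c_v(\xi) = \{\beta^{\pm 2}, \beta^{\pm 1}, 1\}$, and define $\beta'$ similarly. If $c_v(\eta) \ne c_v(\eta')$, the equality $c_v(\xi) = c_v(\xi')$ forces $\beta$ to be a primitive fifth root of unity and $\beta' = \beta^{\pm 2}$. Then $a_v(\eta)$ and $a_v(\eta')$ are the two numbers $\frac 12(1 \pm \sqrt 5)$. Their absolute values differ, so $v \in S$. Thus $2 = \E|a_\eta - a_{\eta'}|^2 \le 5\delta$, and $\delta \ge \frac 25$.

\medskip
{\bf Type (C).} Since $X=Y$ off $S$, we have $\E(X1_S) = \E(Y1_S)$. So $2 = \E|a-b|^2 \le 4\E(X1_S)$. The places with $X \ne 1$ contribute at most $\frac 14$ to $\E(X)$. Hence $\frac 12 \le \E(X1_S) \le \delta + \frac 14$, and $\delta \ge \frac 14$.

\medskip
This proves Theorem \ref{thm3}.

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Suppose $\delta(\pi,\pi') < \frac 18$, as is the case whenever $\delta_L(\pi,\pi') < \frac 18$. By Theorem \ref{thm3}, both forms are monomial. By Proposition \ref{prop:monomial}, they form a Serre pair. The densities of Serre pairs were computed in Section \ref{sec:serre}, and $\delta_L \ge \frac 12$ if the central characters differ. This proves Theorem \ref{thm2} and the inequalities in Theorem \ref{thm1}. The examples of Section \ref{sec:serre} show that these inequalities are sharp.
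\end{proof}

\subsection{The bound $2/7$}
Finally we prove Theorem \ref{thm4}. Let $\pi, \pi'$ be primitive, and suppose $\Sigma = \pi \boxtimes \tilde\pi'$ exists. We may assume $\omega_\pi = \omega_{\pi'}$. If $P=1$, then Lemma \ref{lem:ineq}(2), with $M, M' \le 3$, gives $\delta \ge \frac 13$. So assume $P>1$. Then $\pi$ and $\pi'$ have the same type.

\medskip
{\bf Type (A).} Here $M = M' = P = 2$, and $Q = \ip{\Sigma}{\tilde\Sigma}$ is an integer. If $Q \le 1$, Lemma \ref{lem:ineq}(2) gives $\delta \ge \frac 4{14} = \frac 27$.

Suppose $Q=2$. Since $\ip{\Sigma}{\Sigma} = P = 2$, we have $\Sigma \simeq \tilde\Sigma$. Put $c = c_v(\pi)$ and $c' = c_v(\pi')$. For each $j$, the number $\tr(c^j) \overline{\tr(c'^j)}$ is then real. Its two factors have equal absolute value, because $\Ad \pi \simeq \Ad \pi'$. So $\tr(c'^j) = \pm \tr(c^j)$. If $b = -a$ at $v$, then with $\omega = \det c = \det c'$ we have
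\[ \tr(c^2) = a^2 - 2\omega \bar a, \qquad \tr(c'^2) = a^2 + 2\omega \bar a. \]
These agree up to sign only when $a=0$. Hence $a=b$ at almost all places, contradicting $\E|a-b|^2 = 2$.

\medskip
{\bf Type (B).} If $\pi' = \pi \otimes \psi$, then $\psi^3 = 1$ by the equality of central characters. So Section \ref{sec:compare} gives $\delta \ge \frac 13$ in both subcases.

\medskip
{\bf Type (C).} The shared summand shows that $K$ and $\varepsilon$ are the same for $\pi$ and $\pi'$. By central characters, neither form is isomorphic to the twist of either one by $\varepsilon$. So $\E(\frac{1-a_\varepsilon}2 |a-b|^2) = 1$, for any choice of the sequence defining $\E$. At inert places $|a| = |b| = 1$, so the inert places with $a \ne b$ have lower density at least $\frac 14$.

Also $\pi_K$ and $\pi'_K$ are cuspidal and not isomorphic. By Theorem \ref{thm1} over $K$, the split places of $F$ at which the Euler factors differ have lower density at least $\frac 1{27}$. Therefore
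\[ \delta_L \ge \frac 14 + \frac 1{27} = \frac{31}{108} > \frac 27. \]
This proves Theorem \ref{thm4}.

\end{document}
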